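# The fate of the KdV soliton in periodic FPUT lattices: lifetime, decay law, and true solitary waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-energy solutions near a KdV soliton of width $1/\epsilon$ in periodic Fermi–Pasta–Ulam–Tsingou (FPUT) lattices in which sound is the fastest linear wave. This class includes dimers without any symmetry. We prove that the soliton survives for a time exponentially long in $1/\epsilon$, and we derive its decay law, including the prefactor. The prefactor is determined by a Stokes constant, which we prove is nonzero for generic dimers. Such dimers therefore have no solitary wave near the KdV soliton. Nevertheless, mass dimers and spring dimers have exactly localized traveling waves of arbitrarily small amplitude, for every mass or stiffness ratio. Generically these waves have two humps.

## 1. Introduction

### 1.1 What was known

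Consider
$$m_j\ddot q_j=V_j'(r_j)-V_{j-1}'(r_{j-1}),\qquad r_j=q_{j+1}-q_j .$$
The data are $N$-periodic in $j$, with $N\ge2$. The forces $V_j'(r)=\kappa_jr+\beta_jr^2+\cdots$ are analytic near $0$, and $m_j,\kappa_j>0$. A *dimer* has $N=2$. It is a *mass dimer* if $V_1=V_2$ and a *spring dimer* if $m_1=m_2$.

In the homogeneous lattice, KdV solitons continue to exact, stable solitary waves (Friesecke–Pego [FP]). For periodic lattices the best previous results are the following.

* KdV approximates the dynamics for times $O(\epsilon^{-3})$ [CCPS, GMWZ].
* Mass and spring dimers have *nanopterons*: traveling waves made of a KdV core and a periodic ripple. Faver–Wright [FW] and Faver [F1] obtained ripples that are small beyond all orders and possibly zero. Faver–Hupkes [FH1], using Lombardi's theory [Lo], obtained ripples of prescribed, exponentially small amplitude. See also [DS].
* Simulations show that finite-energy solitons persist for very long times while slowly radiating [GSWW]. Wright [Wr] proved such behavior in a simplified model.
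* Formal and numerical work predicts solitary waves at exceptional mass ratios [VSWP, FH2].

Faver and Hupkes [FH1, §§1.4, 5] ask what the KdV soliton becomes in lattices without symmetry, whether it is metastable, and whether dimers have solitary waves. They conjecture that almost all mass and spring dimers have no long-wave solitary waves. The existence question is still listed as open in [F2]. We address all three questions.

### 1.2 Setting

For integer $j$ put
$$u_j=-\sqrt{m_j}\,\dot q_j,\quad u_{j+1/2}=\sqrt{\kappa_j}\,r_j,\quad d_j=\sqrt{\kappa_j/m_j},\quad d_{j+1/2}=\sqrt{\kappa_j/m_{j+1}} .$$
We call the half-integer components *strains*. On $\ell^2(\frac12\mathbb Z)$, with norm $\|\cdot\|$, the lattice becomes
$$\dot u=JH'(u),\qquad H'(u)=u+n(u),\qquad (Ju)_j=d_{j-1/2}u_{j-1/2}-d_ju_{j+1/2}. \tag{1.1}$$
Here $H$ is the energy, and $n(u)=\sum_{p\ge2}n_pu^p$ vanishes at integer sites. Products of vectors are componentwise, and $v\cdot w$ is bilinear. Small solutions are global because $H$ is conserved.

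A *profile* is a map $U:\mathbb R\to\mathbb C^{2N}$ with components indexed by $\frac12\mathbb Z/N\mathbb Z$. Its samples are $U[\xi]_j=U_j(j-\xi)$. We write $f(x)=\int\hat f(k)e^{ikx}dk$, so $\widehat{fg}=\hat f*\hat g$. On profiles, $J$ is the Fourier multiplier $-iA(k)$, where
$$(A(k)v)_j=-i\big(d_je^{ik/2}v_{j+1/2}-d_{j-1/2}e^{-ik/2}v_{j-1/2}\big).$$

For real $k$, the matrix $A(k)$ is Hermitian and $\overline{A(k)}=-A(-k)$. Its spectrum is symmetric about $0$ and $2\pi/N$-periodic in $k$. It is singular only for $k\in\frac{2\pi}N\mathbb Z$. The kernel of $A(0)$ is spanned by $(\sqrt{m_j})$ on the integer sites and $(\kappa_j^{-1/2})$ on the half-integer sites. The compression of $A'(0)$ to this kernel has eigenvalues $\pm c_s$, where
$$c_s=N\Big(\sum_{j=1}^N m_j\sum_{j=1}^N\kappa_j^{-1}\Big)^{-1/2}$$
is the speed of sound. Let $\mathbf e$ be the positive unit eigenvector for $+c_s$.

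We call the lattice **admissible** if:

* **(H1)** $\sum_{j=1}^N\beta_j\kappa_j^{-3}\neq0$.
* **(H2)** The nonzero eigenvalues $\omega(k)$ are simple and satisfy $\omega'(k)^2\le c_s^2-c_0\,\omega(k)^2$ for some $c_0>0$.

(H1) says that the KdV nonlinearity is present. (H2) says that the spectral gaps are open and sound is the fastest linear wave. **(H2) holds for every dimer with $(m_1,\kappa_1)\ne(m_2,\kappa_2)$**; see §2.

By Rellich's theorem the eigenvalues form analytic periodic branches $\pm\omega_r$, with $|\omega_0|<\omega_1<\dots<\omega_{N-1}$. The eigenprojections are also analytic and periodic, and $P_r$ denotes the one for $\omega_r$. We have $\omega_0=c_sk(1-\theta k^2+O(k^4))$, with $\theta>0$ by (H2). By (H1) we may multiply $u$ by a constant so that $\mathbf e\cdot n_2\mathbf e^2=\theta$, and we do so. The KdV soliton is then $\mathbf e\phi_\epsilon[c_\epsilon t]$, where
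$$\phi_\epsilon(x)=\epsilon^2\sigma(\epsilon x),\qquad \sigma(X)=\tfrac32\operatorname{sech}^2(X/2),\qquad c_\epsilon=c_s(1+\theta\epsilon^2).$$

A traveling wave $U[c_\epsilon t]$ satisfies
$$\hat U=M_\epsilon\widehat{n(U)},\qquad M_\epsilon(k)=(c_\epsilon k-A(k))^{-1}A(k).$$
For $r\ge1$, the equation $c_\epsilon k=\omega_r(k)$ has exactly one root $k_r$, and $0<k_1<k_2<\cdots$. The points $\pm k_r$ are simple poles of $M_\epsilon$. Let $k_*$ be the value of $k_1$ at $\epsilon=0$, so that $k_1=k_*+O(\epsilon^2)$. Put
$$v_*=\omega_1'(k_*),\qquad a_\epsilon=e^{-\pi k_*/\epsilon}.$$

Let $n_*(g)=\sum n_pg^{*p}$, with convolutions over $[0,k]$. In §4 we solve the $\epsilon$-independent Volterra equation
$$g=M_0\,n_*(g)\ \text{ on }(0,k_*),\qquad g(k)=6k\,P_0(k)\mathbf e+O(k^3). \tag{1.2}$$
The **Stokes constant** is the vector $\Theta=\lim_{k\uparrow k_*}(k_*-k)g(k)$.

### 1.3 Results

Below, $U_\epsilon=\mathbf e\phi_\epsilon+O(\epsilon^3e^{-\epsilon|x|/2})$ is the profile constructed in §3.

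**Theorem A (lifetime and decay law).** *Let the lattice be admissible and let $0<b\le\frac18$. There are $\eta,\delta_0,C>0$ such that the following holds for small $\epsilon$ and $\epsilon\le\delta\le\delta_0$. Let $u$ solve (1.1) with*
$$\big\|(1+e^{b\epsilon j})\big(u(0)-\mathbf e\phi_\epsilon[0]\big)\big\|\le\delta\epsilon^{3/2}. \tag{1.3}$$
*Put $t_0=\epsilon^{-5}$. There are $T_*\in(t_0,\infty]$, a position $\xi(t)$, and a Lipschitz function $\nu(t)\in((1-\eta)\epsilon,(1+C\delta)\epsilon]$ on $[0,T_*)$, with $\nu(T_*)=(1-\eta)\epsilon$ if $T_*<\infty$, such that:*

**(a)** *$|\nu(t)-\epsilon|\le C\delta\epsilon$ for $t\le t_0$, and for all $t<T_*$,*
$$\|u(t)-U_{\nu(t)}[\xi(t)]\|^2\le C\big(\delta^2\epsilon^3+|\nu(0)^3-\nu(t)^3|\big).$$

**(b)** *For $t_0\le t<T_*$,*
$$\big\|e^{b\epsilon(j-\xi(t))}\big(u(t)-U_{\nu(t)}[\xi(t)]\big)\big\|\le C\epsilon^{-1/2}e^{-\pi k_*/\nu(t)}.$$

**(c)** *For almost every $t\in[t_0,T_*)$, uniformly as $\epsilon\to0$,*
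$$\dot\nu=-\big(\Gamma_*+o(1)\big)\,\nu^{-2}e^{-2\pi k_*/\nu},\qquad \Gamma_*=\tfrac{4\pi^2}{9}(c_s-v_*)|\Theta|^2 .$$

The soliton has norm of order $\epsilon^{3/2}$, so (1.3) allows perturbations that are a fixed fraction of it. Integrating (c) gives
$$\nu(t)^4e^{2\pi k_*/\nu(t)}=\nu(t_0)^4e^{2\pi k_*/\nu(t_0)}+\big(2\pi k_*\Gamma_*+o(1)\big)(t-t_0). \tag{1.4}$$
Thus the soliton is exponentially long-lived in every admissible lattice. If $\Theta\ne0$, then $T_*<\infty$ and
$$\nu(t)=(1+O(\delta)+o(1))\min\{\epsilon,\ 2\pi k_*/\log t\}\qquad(t_0\le t<T_*).$$

**Corollary B (no one-hump solitary waves).** *Suppose $\Theta\neq0$, and let $\delta_0$ and $\epsilon$ be small. Then no solution satisfying (1.3) stays within $\delta_0\epsilon^{3/2}$ of $\{\mathbf e\phi_\epsilon[\xi]:\xi\in\mathbb R\}$ for all $t>0$. In particular, none is a traveling wave. Moreover, there is no sequence of traveling waves with speeds $c_\epsilon\to c_s$ whose rescaled strain profiles $\epsilon^{-2}Q(X/\epsilon)$ converge to the strains of $\mathbf e\sigma$ in the norm $\|\cosh(bX)\,\cdot\|_{H^1}$.*

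**Theorem C (the Stokes constant is nonzero).** *For the mass dimer with $V'(r)=r+r^2$, we have $\Theta\ne0$ except on a set of mass ratios with no accumulation point in $(0,\infty)$. Next, fix a degree at least $2$ and consider polynomial forces of at most that degree. Among admissible dimers, admissible mass dimers, or admissible spring dimers, $\Theta$ vanishes only on a relatively closed null set of parameters.*

In particular, outside a discrete set of mass ratios, the Faver–Wright ripple is nonzero for all small $\epsilon$. This proves the conjecture of [FH1] for one-hump waves in these families. The restriction to one hump is necessary.

**Theorem D (true solitary waves).** *Every admissible mass dimer and spring dimer has, for a sequence $\epsilon\to0$, exact traveling waves $\Psi[c_\epsilon t]$ with $\Psi$ smooth and exponentially decaying at $\pm\infty$. Uniformly in $x$, either $\Psi=\mathbf e\phi_\epsilon+O(\epsilon^3)$, or*
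$$\Psi=\mathbf e\phi_\epsilon(\cdot-D)+\mathbf e\phi_\epsilon(\cdot+D)+O(\epsilon^3),\qquad\epsilon D\to\infty .$$
*If $\Theta\neq0$, waves of the second kind exist.*

In a two-hump wave, the rear hump absorbs the radiation of the front hump and returns the energy through the overlap of their tails.

Theorem A has three limitations. It follows the soliton only until a fixed fraction of its amplitude is lost. The perturbation must decay ahead of the wave. For $N\ge3$, (H2) is an assumption.

### 1.4 Sources of the ideas

Decay laws of this type were derived formally for other equations in [SK, BGK]. Formal tail computations by an integral equation in Fourier space go back to Akylas–Yang [AY]. We use weighted stability theory [PW, FP], comparison with an integrable equation as in [HW], and an $L^1\to L^2$ smoothing estimate as in [MT]. Our energy balance is a Fermi golden rule in the spirit of [SW]. Translation invariance replaces symmetry as in [FHW]. Multi-pulse orbits near saddle-centers of ODEs appear in [MHO].

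Apart from textbook results, the only theorem we import is the linear stability of the KdV soliton, stated in §5.

## 2. Linear preliminaries

**Dimers satisfy (H2).** Put $\mathfrak p=(\kappa_1+\kappa_2)(m_1^{-1}+m_2^{-1})$ and $\mathfrak q=\kappa_1\kappa_2/(m_1m_2)$. Then
$$\det(\omega-A(k))=\omega^4-\mathfrak p\omega^2+4\mathfrak q\sin^2k,\qquad c_s^2=4\mathfrak q/\mathfrak p. \tag{2.1}$$
We have $\mathfrak p^2>16\mathfrak q$ unless $(m_1,\kappa_1)=(m_2,\kappa_2)$. Hence the nonzero roots are simple, and
$$\omega'^2=\frac{4\mathfrak q(\mathfrak p-\omega^2)\cos^2k}{\mathfrak p^2-16\mathfrak q\sin^2k}\le c_s^2\Big(1-\frac{\omega^2}{\mathfrak p}\Big).$$

**The multiplier.** Since $\overline{P_0(k)}=P_0(-k)$, there is a real vector $\mathbf e_1\perp\mathbf e$ with
$$P_0(k)=\mathbf e\mathbf e^T+ik(\mathbf e_1\mathbf e^T-\mathbf e\mathbf e_1^T)+O(k^2).$$
Because $\mathbf e_1\cdot n_2\mathbf e^2=\mathbf e\cdot n_2\mathbf e\mathbf e_1$, this gives
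$$P_0(k)\big(n_2\mathbf e^2+ik\,n_2\mathbf e\mathbf e_1\big)=\theta(\mathbf e+ik\mathbf e_1)+O(k^2). \tag{2.2}$$

On the branch $\omega$, the matrix $M_\epsilon$ acts as $\omega/(c_\epsilon k-\omega)$. Therefore, for $|\operatorname{Im}k|\le\frac34\epsilon$ and for $|\operatorname{Im}k|=\frac54\epsilon$,
$$M_\epsilon(k)=\frac{P_0(k)}{\theta(\epsilon^2+k^2)}+O\Big(\frac1{\operatorname{dist}(k,\{\pm k_r\})}\Big). \tag{2.3}$$
The only nonreal poles with $|\operatorname{Im}k|\le2\epsilon$ are $\pm i\mu$, where $\mu=\epsilon+O(\epsilon^3)$.

Define $M^\pm f$ by integrating $M_\epsilon\hat fe^{ikx}$ over $\operatorname{Im}k=\pm b'\epsilon$, with fixed $b'\in(0,\frac34]$. For sufficiently localized $f$ this is independent of $b'$. The transpose of $M^+$ is $M^-$. For real $f$, the residue theorem gives
$$M^+f-M^-f=-2\pi i\sum_{r\ge1}\frac{\omega_r}{c_\epsilon-\omega_r'}P_r\hat f\,\Big|_{k=k_r}e^{ik_rx}+\text{c.c.} \tag{2.4}$$
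With $X=\epsilon x$, (2.3) gives
$$\epsilon^2M^\pm=\theta^{-1}\mathbf e\mathbf e^T(1-\partial_X^2)^{-1}+O(\epsilon) \tag{2.5}$$
in operator norm on Sobolev spaces with weight $e^{\pm b'X}$.

Let $\Pi v=\theta^{-1}(\mathbf e\cdot n_2\mathbf ev)\,\mathbf e$. This is a projection onto the span of $\mathbf e$.

**Lemma 1.** *The operator*
$$(\psi,\lambda)\mapsto\Big(\psi-2(1-\partial_X^2)^{-1}\sigma\Pi\psi-\lambda\mathbf e\sigma',\ \int\sigma'\,\mathbf e\cdot\psi\Big)$$
*is invertible on $\operatorname{sech}(\frac34X)H^m\times\mathbb C$ and injective on $e^{-X/20}L^2\times\mathbb C$.*

*Proof.* A kernel element has $\psi=\mathbf ef$, where $f$ decays exponentially and $(1-\partial^2-2\sigma)f=\lambda(1-\partial^2)\sigma'$. Pairing with $\sigma'$ gives $\lambda=0$. Then $f$ is a multiple of $\sigma'$, and the constraint gives $f=0$. The operator is a compact perturbation of the identity, so it is invertible. ∎

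## 3. An almost exact solitary wave

We remove the resonances with the entire filter
$$\chi(k)=\frac1{\epsilon\sqrt\pi}\int_{-k_1}^{k_1}e^{-(k-l)^2/\epsilon^2}dl\ \prod_{r\ge1,\,\pm}\big(1-e^{-(k\mp k_r)^2/\epsilon^2}\big),\qquad \tilde M=\chi M_\epsilon .$$
Let $L$ be a large constant, and take $\epsilon$ small depending on $L$. For real $k$ define
$$\langle k\rangle=\epsilon+|k|,\qquad\langle k\rangle_L=\min\{\langle k\rangle,3/L\},\qquad\rho(k)=\frac1{\epsilon+\big||k|-k_1\big|},\qquad k^\circ=\min\Big\{|k|,\frac{|k|+k_1}2\Big\}.$$
Thus $\langle k\rangle_1=\min\{\langle k\rangle,3\}$. With $y=\pi/\epsilon-L$, put
$$E_p=\langle k\rangle_L^p\,\rho\,e^{-y|k|},\qquad F_p=\langle k\rangle_L^p\,e^{-yk^\circ}.$$
For $|\tau|\le\frac34\epsilon$ we have
$$|1-\chi(k+i\tau)|\le Ce^{-(k_1-|k|)_+^2/\epsilon^2},\qquad|\tilde M(k+i\tau)|\le C\langle k\rangle^{-2}\rho\,e^{-(|k|-k_1)_+^2/2\epsilon^2}. \tag{3.1}$$
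Consequently
$$|\tilde M(k+i\tau)|\,\langle k\rangle^2F_3(k)\le CE_3(k). \tag{3.2}$$

In this section and in Proposition 4, we use a norm on $\mathbb C^{2N}$ for which $\|\Pi\|=1$. Put $f^\#(k)=\sup_{|\tau|\le\epsilon/2}|\hat f(k+i\tau)|$. For scalar $f$ we have $(fg)^\#\le|\hat f|*g^\#$. Write $\phi=\phi_\epsilon$ and $U^0=\mathbf e\phi+\mathbf e_1\phi'$. Then
$$\hat\phi(k)=\frac{3k}{\sinh(\pi k/\epsilon)}\le6\langle k\rangle e^{-\pi|k|/\epsilon},\qquad\widehat{\phi^2}=(\epsilon^2+k^2)\hat\phi,\qquad \phi^\#\le C\langle k\rangle e^{-\pi|k|/\epsilon}.$$

**Proposition 2.** *For small $\epsilon$ there is a real profile $U=U_\epsilon$, analytic in $\epsilon$, with $U=\tilde Mn(U)$. The difference $Y=U-\mathbf e\phi$ satisfies*
$$|Y|+\epsilon^{-1}|\partial_xY|+\epsilon|\partial_\epsilon Y|\le C\epsilon^3e^{-\epsilon|x|/2}. \tag{3.3}$$
*For a fixed large $L$,*
$$(U-U^0)^\#\le LE_3,\qquad U^\#\le CE_1,\qquad n(U)^\#\le Ce^{-yk^\circ}. \tag{3.4}$$

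The point of (3.4) is that it keeps the exact exponent $\pi/\epsilon$ up to the first resonance. Until $L$ is fixed, constants $C$ are independent of $L$.

**Lemma 3.** *For $1\le p,p'\le3$ and $0\le r\le2$, with $\Lambda=C\log L$,*
$$E_p*\big(\langle\cdot\rangle_1^r(E_{p'}+F_{p'})\big)\le\Lambda\langle k\rangle_1^{r+1}F_{p+p'} .$$

*Proof.* Each of the weights $\langle\cdot\rangle_L$, $\langle\cdot\rangle_1$, $\rho$ varies slowly, in the sense that $w(k+t)\le(1+|t|/\epsilon)w(k)$. Let $k=l+l'\ge0$, where $l$ is the argument of $E_p$.

Where $|l'|\ge k_1$, we have $(l')^\circ\ge k^\circ-|l|/2$. The contribution of $F_{p'}$ from this region is therefore at most $C\epsilon^{p+1}\langle k\rangle_1^rF_{p'}(k)$, which is acceptable. Elsewhere $F_{p'}\le CE_{p'}$, so it remains to treat $E_{p'}$.

Put $k_0=\min\{k,k_1\}$ and $t=|l|+|l'|-k_0$. Let $l_0$ be the point of $[0,k_0]$ nearest to $l$. Then
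$$|l|+|l'|\ge k^\circ+t/2,\qquad|l-l_0|\le t,\qquad|l'-(k_0-l_0)|\le2t.$$
Set $w=\langle\cdot\rangle_L^p\rho$ and $\tilde w=\langle\cdot\rangle_L^{p'}\langle\cdot\rangle_1^r\rho$. By slow variation, the convolution is at most
$$Ce^{-yk^\circ}\Big[\int_0^{k_0}w(l)\tilde w(k_0-l)\,dl+\epsilon w(0)\tilde w(k_0)+\epsilon w(k_0)\tilde w(0)\Big].$$
The last two terms are acceptable because $\epsilon\rho(k_0)\le C\langle k\rangle_1$. If $k_0\le k_1/2$, then $\rho\le C$ in the integral and the claim follows.

Otherwise $\langle k\rangle_L=3/L$, and we split the integral at $k_0/2$. For $l\le k_0/2$ we have $\rho(l)\le C$ and $\rho(k_0-l)\le1/\langle l\rangle$. The claim then follows from
$$\int_0^{k_1}\frac{\langle l\rangle_L}{\langle l\rangle}\,dl\le \frac{C\log L}L.$$
The other half is symmetric. ∎

In particular,
$$E_1^{*2}\le\Lambda\langle k\rangle_1F_2,\qquad E_1^{*p}\le\Lambda^2(9\Lambda/L)^{p-3}\langle k\rangle_1^2F_3\quad(p\ge3). \tag{3.5}$$

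*Proof of Proposition 2.* **Step 1: existence.** Let $\mathcal X$ have the norm
$$\|f\|_{\mathcal X}=\epsilon^{-2}\|\cosh(\tfrac34X)f(X/\epsilon)\|_{H^1(dX)}.$$
With $U=U^0+\psi$, we solve $U=\tilde Mn(U)+\lambda\mathbf e\phi'$ in the form
$$\psi-2\tilde M(n_2\mathbf e\phi\psi)-\lambda\mathbf e\phi'=\mathcal F(\psi),\qquad\int\phi'\,\mathbf e\cdot\psi=0. \tag{3.6}$$
Here
$$\mathcal F(\psi)=\mathfrak r(-i\partial_x)\phi+\tilde M\Big[n_2(\mathbf e_1\phi'+\psi)^2+\sum_{p\ge3}n_pU^p\Big],$$
$$\mathfrak r(k)=(\epsilon^2+k^2)\tilde M(k)\big(n_2\mathbf e^2+ik\,n_2\mathbf e\mathbf e_1\big)-\mathbf e-ik\mathbf e_1 .$$
By (2.2), (2.3) and (3.1), $|\mathfrak r|\le C\langle k\rangle^2(1+|k|)\rho$ in the strip $|\operatorname{Im}k|\le\frac34\epsilon$. Hence $\|\mathcal F(0)\|_{\mathcal X}\le C\epsilon^2$. On $\|\psi\|_{\mathcal X}\le\epsilon$, the map $\mathcal F$ has Lipschitz constant $O(\epsilon)$.

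After rescaling, the left side of (3.6) is an $O(\epsilon)$ perturbation of the operator in Lemma 1. Inverting it gives a contraction on a ball $\|\psi\|_{\mathcal X}\le C_0\epsilon^2$, with $|\lambda|\le C\epsilon$.

Pair the equation $U=\tilde Mn(U)+\lambda\mathbf e\phi'$ with $n(U)'$. We have $\int U\cdot n(U)'=0$. Also $\int\tilde Mn(U)\cdot n(U)'=0$, because $\tilde M$ is real, symmetric and commutes with $\partial_x$. Finally, $\int\phi'\mathbf e\cdot n(U)'=(2\theta+o(1))\int\phi\phi'^2\ne0$. Thus $\lambda=0$.

The contraction also works in the same space if $\epsilon$ is replaced in $\tilde M$ and $\phi$ by a complex $\nu$, with $|\nu/\epsilon-1|$ below a small fixed constant. The solution is holomorphic in $\nu$, and $\|U_\nu-\mathbf e\phi_\nu\|_{\mathcal X}\le C\epsilon$. For real $\nu$, the iterates starting from $\psi=0$ do not depend on which space is used. Cauchy's estimate now gives the bounds on $Y$ and $\partial_\epsilon Y$.

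**Step 2: the nonlinear bound.** Suppose $\psi$ lies in the ball and $\psi^\#\le LE_3$. Then $(\mathbf e_1\phi'+\psi)^\#\le CE_2$ and $U^\#\le CE_1$. By Lemma 3 and (3.5), the bracket in $\mathcal F$ has majorant $C\Lambda^2\langle k\rangle^2F_3$. By (3.2),
$$\mathcal F(\psi)^\#\le C\Lambda^2E_3 .$$

**Step 3: the linear bound.** Let $(\psi,\lambda)$ solve (3.6) with a right side $f$ such that $\|f\|_{\mathcal X}\le C\epsilon^2$ and $f^\#\le C\Lambda^2E_3$. Then $(\lambda\phi')^\#\le CE_3$. The number $S=\sup\psi^\#/E_3$ is finite because $\tilde M$ has Gaussian decay. Let $I=(2\tilde M(n_2\mathbf e\phi\psi))^\#$, and fix a large $R_0$. We consider three ranges of $k\ge0$; negative $k$ are treated in the same way.

*For $k\le R_0\epsilon$,* we have $\psi^\#\le C\epsilon\|\psi\|_{\mathcal X}\le C(R_0)E_3$.

*For $k\ge L^{-1/2}$,* Lemma 3 and (3.2) give
$$I\le CS\Lambda\frac{\langle k\rangle_L}{\langle k\rangle}E_3\le CS\Lambda L^{-1/2}E_3.$$

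*For $R_0\epsilon\le k\le L^{-1/2}$,* we have $|\epsilon^2+(k+i\tau)^2|\ge k^2$. So (2.3) and $\|\Pi\|=1$ give
$$I\le(2+CL^{-1/2})\,k^{-2}\,S\,(\hat\phi*E_3).$$
The function $e^{\pi k/\epsilon}E_3/\langle k\rangle^3$ is nondecreasing on $[0,k_1]$. Hence the part of $\hat\phi*E_3$ coming from $[0,k]$ is at most
$$6E_3(k)\int_0^k\langle l\rangle\frac{\langle k-l\rangle^3}{\langle k\rangle^3}\,dl\le\Big(\frac3{10}+\frac C{R_0}\Big)k^2E_3(k).$$
By slow variation, the rest is at most $C\epsilon kE_3(k)$.

For large $R_0$ and $L$, we conclude that $I\le\frac45SE_3$ in the last two ranges. Therefore $S\le C\Lambda^2$, and $C\Lambda^2\le L$ for large $L$.

Steps 2 and 3 show that the contraction preserves the closed set $\{\psi^\#\le LE_3\}$. With (3.5), this gives (3.4). Shifting the Fourier contour gives the bound on $\partial_xY$. ∎

From now on $L$ is fixed.

## 4. The Stokes constant and the radiated power

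Let $g^0=6k(\mathbf e+ik\mathbf e_1)$. Let $\mathcal Y$ be the space of measurable functions on $(0,k_*)$ that are $O(k^3/(k_*-k))$.

**Proposition 4.** *Equation (1.2) has a unique solution $g\in g^0+\mathcal Y$. The function $n_*(g)$ extends continuously to $k_*$, so that*
$$\Theta=-\frac{\omega_1(k_*)}{c_s-v_*}\,P_1(k_*)\,n_*(g)(k_*).$$
*Moreover $a_\epsilon^{-1}\,\widehat{n(U_\epsilon)}(k_1)\to n_*(g)(k_*)$ as $\epsilon\to0$.*

*Proof.* **A simplex bound.** Suppose $|g(l)|\le Cl/(k_*-l)$. On the simplex $l_1+\dots+l_p=k\le k_*$, at most one $l_i$ exceeds $k_*/2$. Its singular factor is cancelled by any other $l_j\le k_*-l_i$. So the integrand of $g^{*p}$ is bounded by $C^p$, on a simplex of volume $k^{p-1}/(p-1)!$. Hence $n_*(g)$ converges, and it is continuous up to $k_*$ when $g$ is continuous. Solutions of (1.2) are continuous, because convolutions of locally bounded functions are.

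**Uniqueness.** For $g,\tilde g\in g^0+\mathcal Y$, we have $n_*(g)-n_*(\tilde g)=\mathcal T*(g-\tilde g)$, where $\mathcal T(l)=12l\,n_2\mathbf e+O(l^2/(k_*-l))$. By (2.3),
$$\big|M_0\big(n_*(g)-n_*(\tilde g)\big)\big|\le\mathcal K|g-\tilde g|, \tag{4.1}$$
where
$$\mathcal Kf(k)=\int_0^k\Big[\frac{12(k-l)}{k^2}+\frac{C(k-l)}{k(k_*-k)(k_*-k+l)}\Big]f(l)\,dl .$$
Let $w=k^3e^{L'k}/(k_*-k)$. Both $\frac{k-l}{k_*-l}$ and $\frac l{k_*-k+l}$ are at most $k/k_*$, so $\mathcal Kw\le(\frac35+C/L')w$. Thus $\mathcal K$ is a contraction in an equivalent norm on $\mathcal Y$. This proves uniqueness.

**Existence and convergence.** Put $g_\epsilon=e^{\pi k/\epsilon}\hat U_\epsilon$ on $[0,k_1]$. By (3.4),
$$|g_\epsilon|\le C\langle k\rangle\rho,\qquad|g_\epsilon-g^0|\le C(\epsilon+k^3\rho).$$
In $\hat U^{*p}(k)$, consider the part where some frequency is negative. We have $\int_{l<0}|\hat U|\le C\epsilon^2$. By (3.4) and (3.5), the convolution of the remaining factors at $k-l\ge k$ is at most $C\epsilon^{-1}(C\Lambda/L)^pe^{-yk}$. Summing over $p$ gives
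$$e^{\pi k/\epsilon}\,\widehat{n(U_\epsilon)}(k)=n_*(g_\epsilon)(k)+O(\epsilon),\qquad0\le k\le k_1. \tag{4.2}$$
Thus $g_\epsilon=M_0n_*(g_\epsilon)+o(1)$, locally uniformly on $(0,k_*)$.

Take any sequence $\epsilon_m\to0$, and let $f=\limsup_{m,m'\to\infty}|g_{\epsilon_m}-g_{\epsilon_{m'}}|$. Then $f\in\mathcal Y$. For fixed $k$, (4.1) holds for these functions up to $o(1)$, so Fatou's lemma gives $f\le\mathcal Kf$. Hence $f=0$.

The pointwise limit $g$ solves (1.2), and the equation makes the convergence locally uniform. The simplex bound holds uniformly for $g_\epsilon$, with $k_1$ in place of $k_*$. Dominated convergence in (4.2) at $k=k_1$ finishes the proof, since $e^{-\pi k_1/\epsilon}=(1+O(\epsilon))a_\epsilon$. ∎

Define the residual $R=(1-\chi)n(U)$ and the linear responses $W^\pm=M^\pm R$. Sampled at $[\xi+c_\epsilon t]$, these satisfy
$$\dot U=J\big(H'(U)-R\big),\qquad\dot W^\pm=J(W^\pm+R). \tag{4.3}$$
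By (3.1) and (3.4), $R^\#\le Ca_\epsilon e^{-||k|-k_1|/\epsilon}$. Hence, for each fixed $b'\in(0,\frac12]$,
$$|R(x)|\le C\epsilon a_\epsilon e^{-\epsilon|x|/2},\qquad|W^\pm(x)|\le C_{b'}\,a_\epsilon e^{\mp b'\epsilon x}. \tag{4.4}$$

**Lemma 5.** *The $N$-periodic function $\xi\mapsto-\langle W^-[\xi],JR[\xi]\rangle$ is $O(a_\epsilon^2)$. Its mean is*
$$\Gamma(\epsilon)=\tfrac9N\big(\Gamma_*+o(1)\big)a_\epsilon^2.$$

*Proof.* The bound follows from (4.4). The mean equals $-\frac1N\int W^-\cdot JR\,dx$. By Parseval's identity this is
$$-\frac{2\pi i}N\sum_\omega\int_{\mathbb R-i0}\frac{\omega^2}{c_\epsilon k-\omega}\,|P_\omega\hat R|^2\,dk,$$
where the sum runs over all branches. The mean is real, so only the half-residues contribute. Since $\chi(k_r)=0$,
$$\Gamma(\epsilon)=\frac{4\pi^2}N\sum_{r\ge1}\frac{\omega_r^2}{c_\epsilon-\omega_r'}\,\big|P_r\widehat{n(U)}\big|^2\Big|_{k=k_r}.$$
The terms with $r\ge2$ are $o(a_\epsilon^2)$ by (3.4). Proposition 4 evaluates the term $r=1$. ∎

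## 5. The dynamics

We use the following theorem of Pego and Weinstein [PW]; see also [MT, §2].

> Let $0<b<1/\sqrt3$ and $\mathcal A=e^{bX}\partial_X(1-\partial_X^2-2\sigma)e^{-bX}$ on $L^2(\mathbb R)$. The generalized kernel of $\mathcal A$ is spanned by $e^{bX}\sigma'$ and $e^{bX}(2\sigma+X\sigma')$. If $\mathcal P$ is its spectral projection, then for some $c>0$,
> $$\|e^{\tau\mathcal A}(1-\mathcal P)\|_{L^2\to H^1}\le C\tau^{-1/2}e^{-c\tau}.$$

Fix $T$ with $\|e^{T\mathcal A}(1-\mathcal P)\|_{L^2\to L^2}\le\frac14$. Constants may depend on $T$. Put
$$\Delta=\frac T{c_s\theta\epsilon^3},\qquad\|v\|_\xi=\|e^{b\epsilon(j-\xi)}v\|,\qquad\mathcal E(U,u)=H(U)+\langle H'(U),u-U\rangle .$$
The quantity $\mathcal E$ measures the energy of the soliton part of $u$. Since $H''$ is close to the identity,
$$\tfrac14\|u-U\|^2\le H(u)-\mathcal E(U,u)\le\|u-U\|^2. \tag{5.1}$$
Weighted norms stay finite, because (1.1) is also an ODE in the intersection of the weighted and unweighted spaces.

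**Lemma 6 (one time step).** *There is $\eta_1>0$ such that the following holds for small $\epsilon$. Let $v(t)=u(t)-U_\nu[\xi+c_\nu t]$, $z=\|v(0)\|_\xi$, and $B=z+\epsilon^{-1/2}a_\nu$. Assume*
$$|\nu/\epsilon-1|\le\eta_1,\qquad\|v(0)\|+z\le\eta_1\epsilon^{3/2}.$$
*Then for $0\le t\le\Delta$,*
$$\|v(t)\|\le C\big(\|v(0)\|+\epsilon^{-3}a_\nu\big),\qquad\|v(t)\|_{\xi+c_\nu t}\le CB. \tag{5.2}$$
*Moreover, there are $\nu_+,\xi_+$ such that*
$$|\nu_+-\nu|\le C\epsilon^{-1/2}z,\qquad\|u(\Delta)-U_{\nu_+}[\xi_+]\|_{\xi_+}\le\tfrac12z+C\epsilon^{-1/2}a_\nu, \tag{5.3}$$
$$\mathcal E(U_{\nu_+}[\xi_+],u(\Delta))-\mathcal E(U_\nu[\xi],u(0))=-\Gamma(\nu)\Delta+O\big(B^2+\epsilon^{-2}a_\nu B\big). \tag{5.4}$$

*Proof.* Constants in this proof do not depend on $\eta_1$. The functions $U,R,W^\pm$ have parameter $\nu$ and are sampled at $[\xi+c_\nu t]$. Let $\mathcal N=n(U+v)-n(U)-n'(U)v=O(v^2)$. By (4.3) and the skew-symmetry of $J$,
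$$\dot v=J\big(v+n'(U)v+\mathcal N+R\big),\qquad\dot{\mathcal E}=-\langle JR,v+n'(U)v\rangle-\langle JH'(U),\mathcal N\rangle . \tag{5.5}$$
By (3.3) and (4.3), $|JH'(U)|\le C\epsilon^3e^{-\epsilon|x|/3}$. Hence $|\dot{\mathcal E}|\le C(a_\nu\|v\|+\epsilon^3\|v\|^2)$. With (5.1) and Gronwall's inequality, this gives the first bound in (5.2).

**Passing to the line.** By the sampling theorem, each $\ell^2$ sequence equals $f[\zeta]$ for a unique profile $f$ with Fourier support in $[-\pi/N,\pi/N]$. The map
$$\mathcal J_\zeta:\ f[\zeta]\mapsto(N\epsilon)^{-1/2}f(X/\epsilon)$$
is an isometry into $L^2(dX)$. The Fourier transform of $\mathcal J_\zeta h$ is bounded by $C\epsilon^{1/2}\|h\|_{\ell^1}$. Put
$$\tau=c_s\theta\epsilon^3t,\qquad\zeta=\xi+c_\epsilon t,\qquad w(\tau)=\mathcal J_\zeta\big(e^{b\epsilon(j-\zeta)}v\big).$$
The centers $\zeta$ and $\xi+c_\nu t$ differ by $O(\eta_1/\epsilon)$.

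Let $K$ be the frequency dual to $X$, and let $k=\epsilon(K+ib)$. The free propagator and the Duhamel kernel have symbols
$$S_\epsilon(\tau)=e^{it(c_\epsilon k-A(k))},\qquad G_\epsilon(\tau)=\frac{-iA(k)}{c_s\theta\epsilon}\,S_\epsilon(\tau)$$
for $|\epsilon K|\le\pi/N$. We set them to zero elsewhere. The kernel $G_\epsilon$ acts on $\epsilon^{-2}(n'(U)v+\mathcal N+R)$.

On a branch $\omega$, (H2) bounds the real part of the exponent:
$$-tb\epsilon\big(c_\epsilon-\omega'(\epsilon K)\big)+O(t\epsilon^3)\le C-c\tau\,\omega(\epsilon K)^2/\epsilon^2 .$$
Also $|\omega(\epsilon K)|\ge c\epsilon|K|$ for $|\epsilon K|\le\pi/N$. Hence, for $0<\tau\le T$,
$$|S_\epsilon|\le Ce^{-c\tau K^2},\qquad|G_\epsilon|\le C\tau^{-1/2}e^{-c\tau K^2}. \tag{5.6}$$

Fix $\tau>0$ and let $K$ stay bounded. Every branch other than $\omega_0$ is damped by a factor $e^{-c\tau/\epsilon^2}$. On $\omega_0$, the exponent tends to $i\tau(K+ib)(1+(K+ib)^2)$. Let $\mathcal A_0$ be $\mathcal A$ without the potential. Together with (5.6), this shows that for each $\tau>0$, in operator norm,
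$$S_\epsilon\to S_0=\mathbf e\mathbf e^Te^{\tau\mathcal A_0},\qquad G_\epsilon\to G_0=-\theta^{-1}(\partial_X-b)S_0 .$$

Let $\mathcal V$ be multiplication by $2n_2\mathbf e\sigma(X)$. Let $\mathcal V_\epsilon=\mathcal J_\zeta\,2n_2\mathbf e\sigma(\epsilon(j-\zeta))\,\mathcal J_\zeta^*$. These operators are uniformly bounded, and
$$\|\mathcal V_\epsilon-\mathcal V\|_{H^1\to L^2}\to0\quad\text{uniformly in }\zeta.$$
To see this, approximate $\sigma$ uniformly by a band-limited function, and truncate the $H^1$ input to a fixed frequency band. For such data the two operators coincide once $\epsilon$ is small.

**Comparison with KdV.** Duhamel's formula reads
$$w(\tau)=S_\epsilon(\tau)w(0)+\int_0^\tau G_\epsilon(\tau-\tau')\mathcal V_\epsilon w(\tau')\,d\tau'+\mathrm{err}(\tau).$$
The error has three sources.

* The forcing $JR$ contributes $W^+(t)-e^{tJ}W^+(0)$ to $v$. By (4.4) and (5.6), its weighted norm is $O(\epsilon^{-1/2}a_\nu)$.
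* The potential $\epsilon^{-2}n'(U)$ differs from $2n_2\mathbf e\sigma(\epsilon(j-\zeta))$ by $O(\eta_1+\epsilon)$ in sup norm.
* The weighted $\ell^1$ norm of $\epsilon^{-2}\mathcal N$ is at most $C\epsilon^{-2}\|v\|\|w\|$. The symbol $G_\epsilon(\tau)$ has $L^2(dK)$ norm $O(\tau^{-3/4})$. So this term contributes at most $C(\tau-\tau')^{-3/4}\epsilon^{-3/2}\|v\|\|w\|$ to the integrand.

Therefore
$$\|\mathrm{err}(\tau)\|\le C\epsilon^{-1/2}a_\nu+C(\eta_1+\epsilon)\int_0^\tau(\tau-\tau')^{-3/4}\|w(\tau')\|\,d\tau'.$$
The singular Gronwall inequality gives $\|w\|\le CB$, which completes (5.2).

The function $\bar w=\mathbf e\,e^{\tau\mathcal A}(\mathbf e\cdot w(0))$ solves the same integral equation with $S_0,G_0,\mathcal V$ and no error. It satisfies $\|\bar w\|\le Cz$ and $\|\bar w\|_{H^1}\le C\tau^{-1/2}z$. Subtract the two equations. The terms containing $S_\epsilon-S_0$, $G_\epsilon-G_0$ and $\mathcal V_\epsilon-\mathcal V$ are uniformly $O(z)$, and they are $o(1)z$ for each $\tau>0$. Gronwall's inequality and dominated convergence give
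$$\|w(T)-\bar w(T)\|\le(C\eta_1+o(1))z+C\epsilon^{-1/2}a_\nu .$$

**Updating the parameters.** By the choice of $T$, $\bar w(T)$ lies within $z/4$ of
$$\mathbf e\,e^{bX}\big(p_1\sigma'+p_2(2\sigma+X\sigma')\big),$$
with real $p_1,p_2=O(z)$. Set
$$\nu_+=\nu+N^{1/2}\epsilon^{-1/2}p_2,\qquad\xi_+=\xi+c_\nu\Delta-N^{1/2}\epsilon^{-5/2}p_1 .$$
By (3.3), the resulting change of $U$, weighted and mapped by $\mathcal J_\zeta$, equals the displayed function up to $(C\eta_1+o(1))z$. Recentering the weight costs a factor $1+O(\eta_1)$. This proves (5.3) for small $\eta_1$.

**Energy balance.** Adding $\langle W^-,v\rangle$ to $\mathcal E$ cancels the term $\langle JR,v\rangle$ in (5.5):
$$\frac d{dt}\big(\mathcal E+\langle W^-,v\rangle\big)=\langle W^-,JR\rangle+\langle W^-,J(n'(U)v+\mathcal N)\rangle-\langle JR,n'(U)v\rangle-\langle JH'(U),\mathcal N\rangle .$$
By Lemma 5, the first term integrates over $[0,\Delta]$ to $-\Gamma(\nu)\Delta+O(a_\nu^2)$. By (4.4), (5.2) and $\|v\|_{\ell^\infty}\le C\epsilon^{3/2}$, the other terms are $O(\epsilon a_\nu B+\epsilon^3B^2)$. Also $|\langle W^-,v\rangle|\le C\epsilon^{-1/2}a_\nu B\le CB^2$.

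Finally, the derivative of $\mathcal E(U,u)$ in a direction $\tilde U$ is $\langle H''(U)\tilde U,u-U\rangle$. So updating the parameters changes $\mathcal E$ by $O(B^2)$. This proves (5.4). ∎

### Proof of Theorem A

Let $\mathcal H(\nu)=H(U_\nu[0])$. Since $\int\sigma^2=6$, (3.3) gives
$$\mathcal H'(\nu)=9\nu^2/N+O(\nu^3).$$
By (4.3), (4.4) and periodicity in $\xi$, we have $H(U_\nu[\xi])=\mathcal H(\nu)+O(\nu^2a_\nu)$.

Start with $(\nu_0,\xi_0)=(\epsilon,0)$ and apply Lemma 6 repeatedly. Let $\nu_m,\xi_m,v_m,z_m,B_m,\mathcal E_m$ denote the quantities at time $m\Delta$. Initially $\|v_0\|+z_0\le C\delta\epsilon^{3/2}$. As long as the lemma applies, (5.3) gives
$$z_m\le2^{-m}z_0+e^{-c/\epsilon}. \tag{5.7}$$
Define $\tilde\nu_m$ by $\mathcal H(\tilde\nu_m)=\mathcal E_m$. Since $|\mathcal E_m-\mathcal H(\nu_m)|\le C\epsilon^{3/2}B_m$,
$$|\tilde\nu_m-\nu_m|\le C\epsilon^{-1/2}B_m\le C\delta\epsilon . \tag{5.8}$$
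Conservation of $H$ and (5.1) give
$$\tilde\nu_m\le(1+C\delta)\epsilon,\qquad\|v_m\|^2\le C\big(\delta^2\epsilon^3+|\tilde\nu_0^3-\tilde\nu_m^3|\big). \tag{5.9}$$
Choose $\delta_0\ll\eta\ll\eta_1^2$. By (5.7)–(5.9), the hypotheses of Lemma 6 hold at step $m$ as long as $\tilde\nu_m>(1-\eta)\epsilon$.

Let $\nu(t)$ interpolate the values $\tilde\nu_m$ linearly. Let $T_*$ be the first time it reaches $(1-\eta)\epsilon$. On step $m$, put $\xi(t)=\xi_m+c_{\nu_m}(t-m\Delta)$. By (5.4) and (5.8), $|\nu(t)-\nu_m|\le C\epsilon^{-1/2}B_m$ on that step. Replacing $U_{\nu_m}$ by $U_{\nu(t)}$ therefore costs $O(B_m)$ in both norms.

By (5.4) and (5.7), $\mathcal E_m$ changes by $O(\delta^2\epsilon^3)$ over any single step, and also over the whole interval $[0,t_0]$. With (5.2) and (5.9), this proves (a) and $T_*>t_0$.

For $m\ge\epsilon^{-3/2}$, (5.3) and (5.7) show that $\nu_{m+1}-\nu_m$ is exponentially small. So $a_{\nu_{m+1}}/a_{\nu_m}=1+o(1)$, and
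$$\frac{z_{m+1}}{a_{\nu_{m+1}}}\le\frac23\,\frac{z_m}{a_{\nu_m}}+C\epsilon^{-1/2}.$$
Hence $B_m\le C\epsilon^{-1/2}a_{\nu_m}$ for $m\ge2\epsilon^{-3/2}$, a range that covers $t\ge t_0$. In this range $a_{\nu(t)}=(1+o(1))a_{\nu_m}$, and (b) follows. The error in (5.4) is now $O(\epsilon^{1/2}a_{\nu_m}^2\Delta)$. Lemma 5 gives
$$\mathcal H(\tilde\nu_{m+1})-\mathcal H(\tilde\nu_m)=-\tfrac9N\big(\Gamma_*+o(1)\big)a_{\nu_m}^2\Delta,$$
which is (c). ∎

### Proof of Corollary B

By (1.4), $T_*<\infty$. Take $t$ just below $T_*$. By (b), $u(t)$ is within $o(\epsilon^{3/2})$ of $\mathbf e\phi_{(1-\eta)\epsilon}[\xi(t)]$ on the sites $j\ge\xi(t)$. In $L^2(0,\infty)$, the function $(1-\eta)^2\sigma((1-\eta)X)$ has positive distance from the set of translates of $\sigma$. Decreasing $\delta_0$ proves the first claim. A traveling wave returns periodically to a lattice translate of its initial state, so it is excluded too.

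Now suppose $Q$ belongs to a sequence as in the last claim. Eliminating the velocities from the traveling wave equation gives
$$(c_\epsilon^2k^2-A^2)\hat Q=A^2\widehat{n(Q)}. \tag{5.10}$$
Hence both profiles $M^\pm n(Q)$ have strains $Q$. By (2.4), their difference is a sum of plane waves with zero strains. An eigenvector of $A(k)$ with nonzero eigenvalue has nonzero strains, so the difference vanishes. The common profile is a traveling wave. By (2.5) it satisfies (1.3) for small $\epsilon$, a contradiction. ∎

## 6. Proof of Theorem C

**Analyticity.** Consider dimers with polynomial forces, including the homogeneous lattice viewed as a dimer. By (2.1), $\det(c_sk-A(k))$ equals $k^4(k_*-k)$ times a nonvanishing analytic function near $[0,k_*]$. The pole of $M_0$ at $0$ has order two. So $k^2(k_*-k)M_0(k)$ is jointly analytic in $k$ and the parameters.

Write
$$g(k_*t)=g^0(k_*t)+\frac{t^3}{1-t}\,z(t),$$
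with $z$ bounded and continuous on $(0,1]$. By (2.2) and the simplex bound, (1.2) becomes a fixed point equation for $z$ that is analytic in $z$ and the parameters. By (4.1), its derivative in $z$ has spectral radius less than $1$. The implicit function theorem shows that $g$ and $\Theta=k_*z(1)$ are analytic near any parameter where a solution exists.

In each family of the theorem, every component of the admissible set accumulates at a homogeneous lattice with $m_j=1$ and $V_j'=r\pm r^2$. The two signs are equivalent under $r\to-r$. It therefore suffices to consider
$$m_j^{-1}=1+(-1)^j\mu_1,\qquad V_j'(r)=r+\big(1+(-1)^j\mu_2\big)r^2 .$$
We show that a solution exists at $\mu_1=\mu_2=0$, and that $\partial_{\mu_1}\Theta$ and $\partial_{\mu_2}\Theta$ are nonzero there.

Undo the constant normalization of $u$. Write the strains of $g$ on even and odd springs as $\varrho_0=s+d$ and $\varrho_1=s-d$. Put $\Phi_j=\varrho_j+\beta_j\varrho_j*\varrho_j$. Here $c_s^2=1-\mu_1^2$. Eliminating the velocities as in (5.10) gives
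$$\begin{aligned}c_s^2k^2s&=(1-\cos k)(\Phi_0+\Phi_1)-i\mu_1\sin k\,(\Phi_0-\Phi_1),\\ c_s^2k^2d&=(1+\cos k)(\Phi_0-\Phi_1)+i\mu_1\sin k\,(\Phi_0+\Phi_1).\end{aligned} \tag{6.1}$$

**The homogeneous lattice.** At $\mu_1=\mu_2=0$, the resonance satisfies $k_*^2=2+2\cos k_*$, so $k_*<\frac32$. We take $d=0$ and solve
$$s=\mathfrak m\,(s*s),\qquad\mathfrak m=\frac{2-2\cos k}{k^2-2+2\cos k},\qquad s=\frac k2+O(k^3).$$
For $0<k\le\frac32$, Taylor's theorem gives
$$1-\frac{k^2}{30}\le\frac{12}{k^4}\,(k^2-2+2\cos k)\le1-\frac{k^2}{30}+\frac{k^4}{1680}.$$
It follows that $\frac{12}{k^2}(1-\frac{k^2}{20})\le\mathfrak m\le\frac{12}{k^2}$. Also,
$$\frac k2\Big(1-\frac{k^2}8\Big)\le s\le\frac k2\qquad\text{implies}\qquad\frac{k^3}{24}\Big(1-\frac{3k^2}{40}\Big)\le s*s\le\frac{k^3}{24}. \tag{6.2}$$
Since $\frac1{20}+\frac3{40}=\frac18$, the map $s\mapsto\mathfrak m\,(s*s)$ preserves the first pair of bounds. It contracts by a factor $\frac35$ in the metric $\sup|s-\tilde s|/k^3$. So the solution exists and satisfies (6.2).

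**The first variations.** Write $\partial_{\mu_1}d=-if$ in the mass case and $\partial_{\mu_2}d=-f$ in the spring case. By (6.1),
$$(2+2\cos k-k^2)\,f=4(1+\cos k)\,(q-s*f), \tag{6.3}$$
where
$$q=\frac{k^2s}{4\sin k}\quad\text{(mass case)},\qquad q=\frac12\,s*s\quad\text{(spring case)}.$$
Near $0$ we have $s*f=O(k^2q)$, so $f>0$ there.

Suppose $f\ge0$ on $[0,k]$. By concavity, $2+2\cos l-l^2\ge4(k_*-l)/k_*$. Hence $f(l)\le k_*(1+\cos l)q(l)/(k_*-l)$ for $l\le k$. Using $s(l)\le l/2$ and $\frac{k-l}{k_*-l}\le\frac k{k_*}$, we get
$$(s*f)(k)\le\frac k2\int_0^k(1+\cos l)\,q(l)\,dl .$$

* In the mass case, $(1+\cos l)q(l)=\frac14l^2s\cot\frac l2\le\frac14l^2$. So $s*f\le\frac{k^4}{24}\le\frac34\cdot\frac{k^2}8$. On the other hand, $q\ge\frac{k^2}8(1+\frac{k^2}6)(1-\frac{k^2}8)\ge0.98\cdot\frac{k^2}8$.
* In the spring case, $s*f\le\frac{k^5}{192}\le\frac9{16}\cdot\frac{k^3}{48}$, while $q\ge0.83\cdot\frac{k^3}{48}$.

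In both cases $s*f\le\frac45q$, so $f(k)>0$. By continuity, these inequalities hold on all of $(0,k_*)$. Then (6.3) gives $\lim_{k\uparrow k_*}(k_*-k)f(k)>0$. So both derivatives of $\Theta$ are nonzero.

A nonzero analytic function has a null zero set, and in one variable its zeros are isolated. ∎

## 7. Proof of Theorem D

The construction uses only §2. Corollary B is needed only for the last sentence of the theorem. In this section $\langle f,g\rangle=\int f\cdot g\,dx$.

**Symmetry.** Let $(Sv)_j=v_{-j}$ for a mass dimer, and $(Sv)_j=v_{1-j}$ for a spring dimer. Then $SA(k)S=-A(-k)$, $S\mathbf e=\mathbf e$, and $S$ commutes with $n$. Call a real profile *symmetric* if $f(x)=Sf(-x)$.

The map $v\mapsto S\bar v$ commutes with $A(k)$. Choose a unit eigenvector $\mathbf p$ for $\omega_1(k_1)$ that is fixed by this map and continuous in $\epsilon$. For symmetric $f$, the number
$$\ell(f)=\bar{\mathbf p}\cdot\hat f(k_1)$$
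is real. By (2.4), $M^+f=M^-f$ exactly when $\ell(f)=0$.

Let $\vartheta(x)=\vartheta_0(\epsilon x)$, where $\vartheta_0$ is smooth, vanishes on $(-\infty,-1]$, and satisfies $\vartheta_0(X)+\vartheta_0(-X)=1$. Put
$$M^\flat=\vartheta M^++(1-\vartheta)M^- .$$
This operator preserves symmetry and satisfies (2.5) on spaces with the two-sided weight $\cosh(b'X)$. Suppose a localized symmetric profile satisfies
$$\Psi=M^\flat n(\Psi),\qquad\ell(n(\Psi))=0 .$$
Then $-c_\epsilon\Psi'=JH'(\Psi)$, so $\Psi$ is a smooth, exact solitary wave.

**One hump.** We now let $U$ denote the symmetric solution of $U=M^\flat n(U)$ near $\mathbf e\phi$. It exists by the contraction principle, because the kernel $\mathbf e\sigma'$ of the limiting operator is antisymmetric. It is continuous in $\epsilon>0$, and $\|U-\mathbf e\phi\|_{\mathcal X}\le C\epsilon$. The same holds with $H^1$ replaced by any $H^m$ in the definition of $\mathcal X$. Therefore, with $h=n(U)$,
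$$\alpha(\epsilon):=\ell(h)=O(\epsilon^m)\quad\text{for every }m.$$
By (2.4),
$$M^+h=U+(1-\vartheta)w,\qquad M^-h=U-\vartheta w, \tag{7.1}$$
where $w$ is a plane wave of amplitude $O(|\alpha|)$.

If $\alpha$ vanishes along a sequence $\epsilon\to0$, we have waves of the first kind. By Corollary B this cannot happen when $\Theta\neq0$. So assume $\alpha\ne0$ for all small $\epsilon$.

**The parameter rectangle.** Fix any small $\bar\epsilon$. For a large integer $m$, put
$$D=\frac{m\pi+\varphi}{k_1},\quad\varphi\in[0,\pi],\qquad s(\epsilon)=\frac{2\epsilon m\pi}{k_1\log(1/|\alpha|)} .$$
Then $s(\bar\epsilon)>\frac52$, and $s(\epsilon)\to0$ as $\epsilon\to0$. So there is an interval $[\epsilon_-,\epsilon_+]\subset(0,\bar\epsilon)$ on which $\frac32\le s\le\frac52$, with $s(\epsilon_-)=\frac32$ and $s(\epsilon_+)=\frac52$. On the rectangle $[\epsilon_-,\epsilon_+]\times[0,\pi]$,
$$e^{-2\epsilon D}\asymp|\alpha|^{s}.$$
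Fixed powers of $\epsilon^{-1}$ and $D$ are $|\alpha|^{-o(1)}$. All estimates below are uniform as $\bar\epsilon\to0$.

**Gluing.** Write $f_\pm=f(\cdot\mp D)$ and $\zeta=\mathbf e(\phi_+'-\phi_-')$. We seek a symmetric $Z$ and a number $\lambda$ such that $\Psi=U_++U_-+Z$ satisfies
$$\Psi=M^\flat n(\Psi)+\lambda\zeta,\qquad\langle\zeta,Z\rangle=0. \tag{7.2}$$
Use the norm
$$\|Z\|_*=\|\varpi Z\|_{H^1(dx)},\qquad\varpi=\frac{\cosh(\epsilon x/20)}{\cosh(\epsilon D/20)}\ge c|\alpha|^{1/16}.$$

Up to $O(\epsilon)$, the linearization of (7.2) is the operator of Lemma 1 with $\sigma$ replaced by $\sigma(\cdot-\epsilon D)+\sigma(\cdot+\epsilon D)$, and with $\mathbf e\sigma'$ replaced by the rescaled $\zeta$. We claim that its inverse on symmetric functions is bounded uniformly as $\epsilon D\to\infty$.

Suppose this fails in weighted $L^2$. Then there are pairs $(Z,\lambda)$ of norm one whose images tend to zero. After translation by $\epsilon D$, a subsequence converges weakly on compact sets to a kernel element of Lemma 1 in $e^{-X/20}L^2\times\mathbb C$. That element is zero. So $\lambda\to0$, and by compactness and symmetry both potential terms tend to zero in norm. Then $Z\to0$, a contradiction. The operator has index zero, so the claim holds in weighted $L^2$. It holds for $\|\cdot\|_*$ because the potential terms are smoothing.

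Next we bound the residual. By (7.1),
$$M^\flat h_\pm-U_\pm=(\vartheta-\vartheta_\pm)w_\pm,$$
which has norm $O(\epsilon^{-1/2}|\alpha|)$. The overlap satisfies
$$(|U_+|+|U_+'|)(|U_-|+|U_-'|)\le Ce^{-\frac32\epsilon\max\{D,|x|\}},\qquad e^{-\frac32\epsilon D}\le C|\alpha|^{9/8}. \tag{7.3}$$
The terms nonlinear in $Z$ are $O(\epsilon^{-2}|\alpha|^{-1/16}\|Z\|_*^2)$, with the corresponding Lipschitz bound. The contraction principle gives a solution of (7.2), continuous on the rectangle, with
$$\|Z\|_*\le C\epsilon^{-1/2}|\alpha|.$$
Consequently
$$\|n(\Psi)-h_+-h_-\|_{L^1}\le C\epsilon|\alpha| . \tag{7.4}$$
It remains to choose $(\epsilon,\varphi)$ so that $\ell(n(\Psi))=0$ and $\lambda=0$.

**Cancelling the radiation.** By (7.4),
$$\Xi_1:=\ell(n(\Psi))/\alpha=2\cos(m\pi+\varphi)+O(\epsilon).$$
This has opposite signs on the sides $\varphi=0$ and $\varphi=\pi$.

**Balancing the forces.** Define
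$$\Xi_2=\langle h_+',\Psi\rangle-\langle M^-h_+',n(\Psi)\rangle .$$
If $\Xi_1=0$, then $\Psi=M^+n(\Psi)+\lambda\zeta$, so $\Xi_2=\lambda\langle h_+',\zeta\rangle$. Moreover $\langle h_+',\zeta\rangle=(2\theta+o(1))\int\phi\phi'^2\neq0$. So a common zero of $\Xi_1$ and $\Xi_2$ gives a solitary wave.

Using (7.1), $h_+'=n'(U_+)U_+'$ and $\langle h',U\rangle=0$, we have
$$\Xi_2=-\big\langle U_+',\ n(\Psi)-h_+-n'(U_+)(U_-+Z)\big\rangle+\big\langle(\vartheta_+w_+)',\,n(\Psi)\big\rangle .$$
The second entry of the first pairing equals
$$h_-+O\big(|U_+||U_-|^2+|U_-||Z|+|Z|^2\big).$$
By (7.3) and the bound on $Z$, the three error terms contribute $O(|\alpha|^{9/4-o(1)})$, $O(|\alpha|^{33/16-o(1)})$ and $O(\epsilon^2\alpha^2)$. Applying (7.4) to the second pairing, we obtain
$$\Xi_2=-\langle M^-h',h\rangle-\langle M^-h_+',h_-\rangle+O(\epsilon\alpha^2).$$

As in Lemma 5, only half-residues contribute to the first term:
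$$-\langle M^-h',h\rangle=\frac{4\pi^2k_1\,\omega_1(k_1)}{c_\epsilon-\omega_1'(k_1)}\,\alpha^2 .$$
The second term is
$$\langle M^-h_+',h_-\rangle=2\pi\int_{\operatorname{Im}k=-\epsilon/2}ik\,e^{-2ikD}\,\hat h(-k)\cdot M_\epsilon(k)\hat h(k)\,dk .$$
Since $h$ decays at rate $\frac32\epsilon$, we may move the contour to $\operatorname{Im}k=-\frac54\epsilon$. There the integral is $O(\epsilon^6e^{-5\epsilon D/2})$. We cross only the pole $-i\mu$, where $M_\epsilon$ has residue $(\mathbf e\mathbf e^T+o(1))/(-2i\theta\epsilon)$. Since $\int e^{\pm X}\sigma^2=12$, we have $\mathbf e\cdot\hat h(\pm i\mu)=(6\theta/\pi+o(1))\epsilon^3$. The second term is therefore $(72\theta+o(1))\epsilon^6e^{-2\mu D}$.

Altogether,
$$\Xi_2=\Big(\frac{4\pi^2c_sk_*^2}{c_s-v_*}+o(1)\Big)\alpha^2-\big(72\theta+o(1)\big)\epsilon^6e^{-2\mu D},\qquad\epsilon^6e^{-2\mu D}=|\alpha|^{s+o(1)} .$$
So $\Xi_2<0$ on the side $\epsilon=\epsilon_-$, where $s=\frac32$. Likewise $\Xi_2>0$ on the side $\epsilon=\epsilon_+$, where $s=\frac52$.

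By the Poincaré–Miranda theorem, $\Xi_1$ and $\Xi_2$ have a common zero in the rectangle. The corresponding $\Psi$ is an exponentially localized traveling wave of the second kind, with $\epsilon<\bar\epsilon$. Since $\bar\epsilon$ was arbitrary, Theorem D follows. ∎

## References

[AY] T. R. Akylas, T.-S. Yang, On short-scale oscillatory tails of long-wave disturbances, *Stud. Appl. Math.* 94 (1995).

[BGK] E. S. Benilov, R. Grimshaw, E. P. Kuznetsova, The generation of radiating waves in a singularly-perturbed Korteweg–de Vries equation, *Physica D* 69 (1993).

[CCPS] M. Chirilus-Bruckner, C. Chong, O. Prill, G. Schneider, Rigorous description of macroscopic wave packets in infinite periodic chains of coupled oscillators by modulation equations, *Discrete Contin. Dyn. Syst. S* 5 (2012).

[DS] S. Deng, S.-M. Sun, Existence of generalized solitary waves for a diatomic Fermi–Pasta–Ulam–Tsingou lattice, arXiv:2408.02017.

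[F1] T. E. Faver, Nanopteron-stegoton traveling waves in spring dimer Fermi–Pasta–Ulam–Tsingou lattices, *Quart. Appl. Math.* 78 (2020).

[F2] T. E. Faver, Phase-shifted nanopteron solutions to a singularly perturbed Korteweg–de Vries equation, arXiv:2608.19097.

[FH1] T. E. Faver, H. J. Hupkes, Mass and spring dimer Fermi–Pasta–Ulam–Tsingou nanopterons with exponentially small, nonvanishing ripples, arXiv:2207.05121.

[FH2] T. E. Faver, H. J. Hupkes, Micropterons, nanopterons and solitary wave solutions to the diatomic Fermi–Pasta–Ulam–Tsingou problem, arXiv:2010.02107.

[FHW] T. E. Faver, H. J. Hupkes, J. D. Wright, Small-amplitude periodic traveling waves in dimer Fermi–Pasta–Ulam–Tsingou lattices, arXiv:2412.17733.

[FP] G. Friesecke, R. L. Pego, Solitary waves on FPU lattices I–IV, *Nonlinearity* 12 (1999), 15 (2002), 17 (2004).

[FW] T. E. Faver, J. D. Wright, Exact diatomic Fermi–Pasta–Ulam–Tsingou solitary waves with optical band ripples at infinity, *SIAM J. Math. Anal.* 50 (2018).

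[GMWZ] J. Gaison, S. Moskow, J. D. Wright, Q. Zhang, Approximation of polyatomic FPU lattices by KdV equations, *Multiscale Model. Simul.* 12 (2014).

[GSWW] N. Giardetti, A. Shapiro, S. Windle, J. D. Wright, Metastability of solitary waves in diatomic FPUT lattices, *Math. Eng.* 1 (2019).

[HW] A. Hoffman, C. E. Wayne, A simple proof of the stability of solitary waves in the Fermi–Pasta–Ulam model near the KdV limit, arXiv:0811.2406.

[Lo] E. Lombardi, *Oscillatory Integrals and Phenomena Beyond all Algebraic Orders*, Lecture Notes in Math. 1741, Springer, 2000.

[MHO] A. Mielke, P. Holmes, O. O'Reilly, Cascades of homoclinic orbits to, and chaos near, a Hamiltonian saddle-center, *J. Dynam. Differential Equations* 4 (1992).

[MT] T. Mizumachi, N. Tzvetkov, $L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method, arXiv:1403.5321.

[PW] R. L. Pego, M. I. Weinstein, Asymptotic stability of solitary waves, *Comm. Math. Phys.* 164 (1994).

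[SK] H. Segur, M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, *Phys. Rev. Lett.* 58 (1987).

[SW] A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, *Invent. Math.* 136 (1999).

[VSWP] A. Vainchtein, Y. Starosvetsky, J. D. Wright, R. Perline, Solitary waves in diatomic chains, *Phys. Rev. E* 93 (2016), 042210.

[Wr] J. D. Wright, A simple model of radiating solitary waves, arXiv:2202.06339.
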